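# Kähler metrics with Ricci curvature bounded above on complements of subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be an analytic subset of codimension at least two in a compact Kähler manifold $M$. The main theorem of Gao, Yau and Zhou states that $M\setminus N$ has no complete Kähler metric with $-\lambda\le \mathrm{Ric}\le 0$. We remove the lower bound, replace the upper bound by a sharp positive threshold imposed only near $N$, and show that the metric completion is then compact. We also treat klt singularities in all dimensions. Finally, we show that the lower Ricci bound in the Mok–Yau pseudoconvexity theorem can be removed in dimension two, and in no higher dimension.

## 1. Introduction

We write $dd^c=i\partial\bar\partial$, $\omega=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$ and $\mathrm{Ric}(\omega)=-dd^c\log\det g$. The largest eigenvalue of $\mathrm{Ric}(\omega)$ with respect to $\omega$ at $x$ is denoted by $\mathrm{Ric}^{\max}(x)$. Compact manifolds and spaces are connected, and $n\ge2$ is the complex dimension.

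### Known results

Mok and Yau [MY] proved that a bounded domain in $\mathbb C^n$ carrying a complete Kähler metric with
$$-\lambda\omega\le \mathrm{Ric}(\omega)\le 0\tag{1}$$
is pseudoconvex. Ganguly [Ga] recently proved an analogue for expanding solitons. No curvature assumption is needed if the domain has $C^1$ boundary (Ohsawa [Oh]) or is the interior of its closure (Diederich–Pflug [DiP]). These last two results do not apply to complements of subvarieties.

The main theorem of Gao–Yau–Zhou [GYZ, Theorem 1.3] states that no complete Kähler metric on $M\setminus N$ satisfies (1), where $M$ is compact Kähler and $\operatorname{codim}N\ge2$. They also state versions for Kähler–Einstein metrics near canonical and klt singularities, by reduction to quotient singularities in codimension two. To my knowledge these are the strongest previous results on $M\setminus N$. Both [MY] and [GYZ] use the lower bound in (1) through Yau's Schwarz lemma.

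### New results

Every Kähler metric $\omega$ on $M\setminus N$ extends to a closed positive current on $M$, so it has plurisubharmonic (psh) local potentials $\varphi$. Put
$$c(\omega,N)=\sup\{c\ge0:\ e^{-c\varphi}\text{ is integrable near every point of }N\}.$$
By Skoda's theorem, $c(\omega,N)\in(0,\infty]$.

**Theorem A.** *Let $M$ be a compact Kähler manifold, $N\ne\emptyset$ an analytic subset of codimension at least two, and $\omega$ any Kähler metric on $M\setminus N$. Suppose that*
$$\limsup_{x\to N}\mathrm{Ric}^{\max}(x)<c(\omega,N).\tag{2}$$
*This holds, for example, if $\mathrm{Ric}(\omega)\le0$ near $N$. Then the metric completion of $(M\setminus N,\omega)$ is compact. In particular, $\omega$ has finite diameter and is not complete.*

*The threshold is sharp: in every dimension $n$ and every codimension $2\le k\le n$ there is a complete example for which the two sides of (2) are equal.*

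Thus every complete Kähler metric on $M\setminus N$ has a definite amount of positive Ricci curvature at infinity. If its Lelong numbers vanish on $N$, its Ricci curvature is unbounded above.

A normal space $X$ is *of klt type* at a point if, near that point, $(X,D)$ is klt for some effective $\mathbb Q$-divisor $D$.

**Theorem B.** *Let $X$ be a compact normal Kähler space and $Z\supset X_{\rm sing}$ an analytic subset of codimension at least two. Let $Z_0$ be a connected component of $Z$ along which $X$ is of klt type. Let $\omega$ be a Kähler metric on $X\setminus Z$ with $\limsup_{x\to Z_0}\mathrm{Ric}^{\max}(x)\le0$. Then a punctured neighbourhood of $Z_0$ is totally bounded for $\omega$. In particular, $\omega$ is not complete.*

The singularities need not be quotient singularities, and nothing is assumed near the other components of $Z$. One cannot replace klt by log canonical, as the cusps of Baily–Borel compactifications of ball quotients show.

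The next two theorems concern ambient manifolds that need not be compact.

**Theorem C.** *Let $\Omega$ be a domain in a complex surface. If $\Omega$ carries a complete Kähler metric with $\mathrm{Ric}\le0$, then $\Omega$ is locally Stein. Consequently, an arbitrary domain in a Stein surface is Stein if and only if it carries such a metric.*

**Theorem D.** *Let $2\le k\le n-1$.*

1. *The bounded non-pseudoconvex domain $(\mathbb B^k\setminus\{0\})\times\mathbb D^{n-k}$ carries a complete Kähler metric with $\mathrm{Ric}<0$.*
2. *There are a pseudoconvex domain $M\subset\mathbb C^n$ and a linear subspace $L$ of codimension $k$ meeting $M$ such that $M\setminus L$ carries a complete Kähler–Einstein metric with negative Ricci curvature.*

Theorem D(2) contradicts Remark 2.1 of the arXiv version of [GYZ], which asserts that their theorem is local and holds for noncompact $M$. The local bound $\omega\ge C\,dd^c|z|^2$, claimed in (2.4) there, fails in this example. So a global argument is needed when $\dim N>0$, even under (1). Our proofs do not use the results of [GYZ].

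### Method

As in [MY] and [GYZ], an upper Ricci bound controls the volume form by plurisubharmonicity. The idea of passing from the volume form to the diameter through an auxiliary Monge–Ampère equation is due to Guo, Phong, Song and Sturm [GPSS1, GPSS2]. Their estimates were extended to currents with minimal singularities in big classes by Nguyen–Vu [NV] and Do–Nguyen–Vu [DNV].

Here the singularities of $\omega$ along $N$ are unknown and need not be minimal. Theorem 3.1 gives a diameter bound with no assumption on the singularity type. Its proof uses the work of Darvas, Di Nezza and Lu.

## 2. Tools

Write $\Delta u=g^{j\bar k}u_{j\bar k}$, $\langle\partial u,\partial v\rangle=\operatorname{Re}(g^{j\bar k}u_jv_{\bar k})$ and $\mathrm{Vol}(A)=\int_A\omega^n$. Integrals with no indicated measure are taken against $\omega^n$. Metric balls are denoted by $B_\omega(x,s)$. We use the following known results.

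**(T1) Extension.** A closed positive $(1,1)$-current on a manifold extends as such across an analytic set of codimension at least two [Ha]. It extends across any proper analytic set near which it has locally finite mass (Skoda–El Mir, see [De, III.2]). On a normal space, a psh function defined off an analytic set of codimension at least two extends across it, and so is locally bounded above [GR].

**(T2) Integrability** [Sk]. Let $u\not\equiv-\infty$ be psh on a connected manifold. Near each point, $e^{-cu}$ is integrable for all small $c>0$. This holds for all $c>0$ if the Lelong number of $u$ at the point vanishes.

**(T3) Non-pluripolar products.** Let $(Y,\beta)$ be a compact Kähler manifold. Non-pluripolar products of closed positive $(1,1)$-currents on $Y$ have finite mass, put no mass on pluripolar sets, and are local in the plurifine topology [BEGZ]. For a smooth closed real $(1,1)$-form $\theta$ and a $\theta$-psh function $u$, let $\mathrm{MA}(u)$ be the non-pluripolar product $\langle(\theta+dd^cu)^n\rangle$. If $u\le u'+C$, then $\int_Y\mathrm{MA}(u)\le\int_Y\mathrm{MA}(u')$ [WN].

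**(T4) Prescribed singularities.** Let $\varphi\le0$ be $\theta$-psh with $\int_Y\mathrm{MA}(\varphi)>0$. The envelope $\phi=P_\theta[\varphi]$ is a model potential satisfying $\phi\ge\varphi$ and $\int_Y\mathrm{MA}(\phi)=\int_Y\mathrm{MA}(\varphi)$ [DDL1]. Let $\lambda>0$, and let $0\le F\in L^q(Y,\beta^n)$ with $q>1$ and $\int_Y F\beta^n>0$. Then there is a $\theta$-psh function $w$ with
$$\phi-C\le w\le\phi+C,\qquad \mathrm{MA}(w)=e^{\lambda w}F\beta^n$$
for some constant $C$ [DDL2, Theorem A].

**(T5) Mixed inequality** [Di]. Let $\omega$ be a Kähler form and $v$ a bounded $\omega$-psh function. If $(\omega+dd^cv)^n\ge h^n\omega^n$ with $h\ge0$, then $(\omega+dd^cv)\wedge\omega^{n-1}\ge h\,\omega^n$.

We also need De Giorgi's iteration lemma.

**Lemma 2.1.** *Let $A,\alpha>0$ and $b>1$. If $a_{j+1}\le Ab^ja_j^{1+\alpha}$ for all $j\ge0$ and $\inf_j a_j>0$, then $a_0>A^{-1/\alpha}b^{-1/\alpha^2}$.*

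*Proof.* Otherwise induction gives $a_j\le a_0b^{-j/\alpha}\to0$. ∎

## 3. A diameter bound for currents with arbitrary singularities

**Theorem 3.1.** *Let $(Y,\beta)$ be a compact Kähler manifold and $T$ a closed positive $(1,1)$-current on $Y$. Let $E$ be a nonempty proper analytic subset of $Y$, and $V$ an open neighbourhood of $E$. Suppose that $\omega=T|_{V\setminus E}$ is a smooth Kähler form and that*
$$\omega^n=f\beta^n,\qquad f\in L^p(V,\beta^n)\ \text{ for some }p>1.$$
*Then for every compact $K\subset V$, the set $K\setminus E$ is totally bounded in $(V\setminus E,\omega)$.*

*Proof.* Choose an open set $W$ with $K\cup E\subset W\Subset V$, and put $U=W\setminus E$. Write $T=\theta+dd^c\varphi$ with $\theta$ smooth and $\varphi\le0$. The function $\varphi$ is smooth on $V\setminus E$, and $\mathrm{MA}(\varphi)=f\beta^n$ on $V$. Hence $m=\int_Y\mathrm{MA}(\varphi)>0$. Let $\phi$ be as in (T4). Fix $r>n$ and let $r'=r/(r-1)$.

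**Step 1.** *For every $0\le h\in L^r(U,\omega^n)$ there are a bounded $\omega$-psh function $v$ on $U$ and a constant $c>0$ such that $\Delta v\ge ch-n$ in the sense of distributions.*

Choose $\ell<\infty$ so large that
$$\frac1q:=\frac nr+\frac1p\Big(1-\frac nr\Big)+\frac1\ell<1.$$
By (T2), choose $\lambda>0$ with $e^{-\lambda\varphi}\in L^\ell(Y,\beta^n)$. By Hölder's inequality, the function
$$F=\mathbf 1_U(1+h)^nf\,e^{-\lambda\varphi}=\mathbf 1_U\big[(1+h)^rf\big]^{n/r}f^{1-n/r}e^{-\lambda\varphi}$$
belongs to $L^q(Y,\beta^n)$. Let $w$ be given by (T4), and put $v=w-\varphi$ on $V\setminus E$. Since $\phi\ge\varphi$, the function $v$ is bounded below. Moreover,
$$(\omega+dd^cv)^n=e^{\lambda v}(1+h)^n\omega^n\quad\text{on }U.\tag{3}$$

We claim that $v$ is bounded above on $U$. It is upper semicontinuous on $V\setminus E$, which contains the compact (possibly empty) set $\partial W$. Choose $a>0$ such that $v<a$ on $\partial W$ and $\{v=a\}$ has Lebesgue measure zero. Define
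$$u=\max(\varphi,w-a)\ \text{ on }W,\qquad u=\varphi\ \text{ on }Y\setminus W.$$
Since $u=\varphi$ near $\partial W$, the function $u$ is $\theta$-psh. Also $u\le\phi+C$, so $\int_Y\mathrm{MA}(u)\le m$ by (T3).

Let $A=U\cap\{v>a\}$. By plurifine locality, $\mathrm{MA}(u)=\mathrm{MA}(w)$ on $A$. On the open set
$$O=(Y\setminus\overline W)\cup\{x\in V\setminus E:\ v(x)<a\}$$
we have $u=\varphi$. The sets $A$ and $O$ are disjoint. The complement of their union lies in $E\cup(U\cap\{v=a\})$, which is $\mathrm{MA}(\varphi)$-null. Using (3), we obtain
$$m\ \ge\ \int_A\mathrm{MA}(w)+\int_O\mathrm{MA}(\varphi)\ \ge\ e^{\lambda a}\,\mathrm{Vol}(A)+m-\mathrm{Vol}(A).$$
Hence $\mathrm{Vol}(A)=0$. So $v\le a$ almost everywhere on $U$, and therefore everywhere, because $v$ is $\omega$-psh. This proves the claim. Step 1 now follows from (3) and (T5).

**Step 2.** *There is a constant $C$ such that every Lipschitz function $\eta$ with compact support in $U$ satisfies*
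$$\|\eta^2\|_{L^{r'}(U,\omega^n)}\le C\int\big(|\partial\eta|^2+\eta^2\big).\tag{4}$$

Take $h$, $v$ and $c$ as in Step 1. Put $b=1+\sup_Uv-v$, so that $1\le b\le B$ for some constant $B$. Bounded quasi-psh functions lie in $W^{1,2}_{\rm loc}$. By mollification, we may therefore test the inequality $-\Delta b\ge ch-n$ against $\eta^2/b$. This gives
$$\int(ch-n)\frac{\eta^2}b\le\int\Big(\frac{2\eta}b\langle\partial b,\partial\eta\rangle-\frac{\eta^2}{b^2}|\partial b|^2\Big)\le\int|\partial\eta|^2.$$
Thus
$$\int h\eta^2\le\frac Bc\int\big(|\partial\eta|^2+n\eta^2\big),$$
where $B/c$ depends on $h$ but not on $\eta$. So the functionals $h\mapsto\int h\eta^2$, taken over all $\eta$ with $\int(|\partial\eta|^2+\eta^2)\le1$, are pointwise bounded on $L^r(U,\omega^n)$. The uniform boundedness principle gives (4).

**Step 3.** *Inequality (4) holds for every bounded $\omega$-Lipschitz function $\eta$ on $V\setminus E$ that vanishes outside a compact subset of $W$.*

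There is a function $\psi\le0$, smooth on $Y\setminus E$ and tending to $-\infty$ along $E$, with $dd^c\psi\ge-C\beta$ [DP, Lemma 2.1]. After multiplying by a cutoff function equal to $1$ near $E$, we may assume that $\psi$ has compact support in $V$.

For $t>0$ put $\chi_t=(1+\psi/t)_+$. The vector field $\chi_t\nabla\psi$ has compact support in $V\setminus E$. Integration by parts gives
$$\int_{V\setminus E}|\partial\chi_t|^2=-\frac1t\int_{V\setminus E}\chi_t\,\Delta\psi\le\frac{Cn}t\int_{V\setminus E}\beta\wedge\omega^{n-1}.$$
The last integral is finite by (T3), so the left side tends to $0$ as $t\to\infty$. Moreover $\chi_t$ vanishes near $E$ and increases to $1$ off $E$, and $\mathrm{Vol}(V\setminus E)<\infty$. Apply (4) to $\chi_t\eta$ and let $t\to\infty$.

**Step 4.** *Conclusion.*

Choose an open set $W'$ with $K\cup E\subset W'\Subset W$. Its boundary is a compact subset of $V\setminus E$ disjoint from the closed subset $K\setminus E$. Hence there is $s_*\in(0,1]$ such that $B_\omega(x,s_*)\subset W'$ for all $x\in K\setminus E$.

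Fix such an $x$ and $0<s\le s_*$. Put $s_j=s/2+2^{-j-1}s$ and $a_j=\mathrm{Vol}\,B_\omega(x,s_j)$. Let $\eta_j$ be the piecewise linear function of $d(x,\cdot)$ that equals $1$ on $B_\omega(x,s_{j+1})$ and $0$ outside $B_\omega(x,s_j)$. Its Lipschitz constant is at most $2^{j+2}/s$. Hölder's inequality and Step 3 give
$$a_{j+1}\le\int\eta_j^2\le a_j^{1/r}\|\eta_j^2\|_{L^{r'}}\le C\,4^js^{-2}a_j^{1+1/r}.$$
Since $a_j\ge\mathrm{Vol}\,B_\omega(x,s/2)>0$, Lemma 2.1 yields
$$\mathrm{Vol}\,B_\omega(x,s)\ge c\,s^{2r},$$
with $c>0$ independent of $x$ and $s$. A $2s$-separated subset of $K\setminus E$ therefore has at most $m/(cs^{2r})$ points. Hence $K\setminus E$ is totally bounded. ∎

## 4. Proofs of Theorems A and B

### Proof of Theorem A

By (T1), $\omega$ extends to a closed positive current $T$ on $M$. By (2), there are numbers $0<\kappa<c<c(\omega,N)$ such that $\mathrm{Ric}(\omega)\le\kappa\omega$ near $N$.

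In a small coordinate ball around a point of $N$, write $T=dd^c\varphi$. The function $\log\det g+\kappa\varphi$ is psh off $N$, so by (T1) it is locally bounded above near $N$. Thus, locally,
$$\det g\le Ce^{-\kappa\varphi}\in L^{c/\kappa}.$$
By compactness, the density of $\omega^n$ lies in $L^{c/\kappa}(M)$. Theorem 3.1 with $Y=V=K=M$ and $E=N$ shows that $M\setminus N$ is totally bounded, so its completion is compact. Since $M\setminus N$ is not compact, it is not complete.

*Sharpness.* On $\mathbb C^k\setminus\{0\}$ put $t=\log|z|^2$. For a smooth function $G$,
$$dd^cG(t)=G'\,dd^ct+G''\,i\partial t\wedge\bar\partial t.\tag{5}$$
With respect to $dd^c|z|^2$, this form has the eigenvalue $e^{-t}G'$ with multiplicity $k-1$, and the eigenvalue $e^{-t}G''$.

Choose $G$ with $G',G''>0$ such that
$$G(t)=t-\log(-t)\ \text{ for }t\le-4,\qquad G'(t)=\frac{2e^t}{1+e^t}\ \text{ for }t\ge4.$$
Then $\omega=dd^cG(t)$ is a multiple of the Fubini–Study metric near infinity, so it is a Kähler metric on $\mathbb P^k\setminus\{0\}$. It is complete, because $\omega\ge i\partial\log|t|\wedge\bar\partial\log|t|$ near $0$. Near $0$ we also have $e^{-cG}=|z|^{-2c}|t|^c$, so $c(\omega,\{0\})=k$.

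For $t\le-4$,
$$\log\det g=Q(t):=-kt+(k-1)\log(1-1/t)-2\log(-t).$$
The Ricci eigenvalues are $-Q'/G'$ and $-Q''/G''$. They tend to $k$ and $-2$ respectively as $t\to-\infty$. So both sides of (2) equal $k$. Products with flat tori give examples in every dimension $n\ge k$. ∎

### Proof of Theorem B

Let $\pi:Y\to X$ be a projective resolution that is an isomorphism over $X\setminus Z$. Then $Y$ is a compact Kähler manifold. Fix a Kähler form $\beta$ on it.

*Extension of $\pi^*\omega$.* Let $o\in Z$. Choose a neighbourhood $X_o$ of $o$ and a finite branched covering $\tau:X_o\to\mathbb B^n$. The set $A=\tau(Z\cap X_o)$ is analytic of codimension at least two. By (T1), the closed positive current $\tau_*\omega$ on $\mathbb B^n\setminus A$ extends to $\mathbb B^n$. Write the extension as $dd^c\gamma$ with $\gamma$ psh, and put $u=\gamma\circ\tau$.

Over the complement of $A$ and of the branch locus, we have $dd^cu=\tau^*\tau_*\omega\ge\omega$. Since $dd^cu$ is positive and $\omega$ puts no mass on proper analytic sets,
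$$dd^cu\ge\omega\quad\text{on }X_o\setminus Z.\tag{6}$$
As $u\circ\pi$ is psh, (6) shows that $\pi^*\omega$ has locally finite mass near $\pi^{-1}(Z)$. By (T1), it extends to a closed positive current $T$ on $Y$.

*The volume form.* Now let $o\in Z_0$, and let $(X,D)$ be klt near $o$ with $D\ge0$. Choose $m$ such that $mD$ is integral and $m(K_X+D)$ is Cartier near $o$, and let $\sigma$ be a local generator of the corresponding sheaf. In coordinates on the regular locus,
$$\sigma=s^{-1}(dz_1\wedge\dots\wedge dz_n)^{\otimes m}$$
with $s$ holomorphic. The expression $\mu=|s|^{-2/m}(dd^c|z|^2)^n$ does not depend on the coordinates.

Write $\pi^*\mu=H\beta^n$. Then $H\in L^q$ near $\pi^{-1}(o)$ for some $q>1$. Indeed, on a log resolution dominating $Y$, the measure $H^q\beta^n$ has density locally comparable to $\prod|y_j|^{2e_j(q)}$. The exponents $e_j(q)$ are affine in $q$, and $e_j(1)>-1$ by the klt condition.

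By (T2), Hölder's inequality and compactness of $\pi^{-1}(o)$, we can choose $\kappa>0$ and $p>1$ such that $e^{-\kappa u\circ\pi}H\in L^p$ near $\pi^{-1}(o)$. By hypothesis, $\mathrm{Ric}(\omega)\le\kappa\omega$ near $o$. By (6), the function
$$\log(\omega^n/\mu)+\kappa u=\log\det g+\tfrac1m\log|s|^2+\kappa u$$
is therefore psh off $Z$ in a neighbourhood of $o$. By (T1) it is bounded above near $o$. Hence
$$\pi^*\omega^n\le Ce^{-\kappa u\circ\pi}H\beta^n\quad\text{near }\pi^{-1}(o).$$

By compactness of $Z_0$, there is $p>1$ such that the density of $\pi^*\omega^n$ lies in $L^p$ on a neighbourhood $V$ of $E=\pi^{-1}(Z_0)$. We may take $V$ disjoint from $\pi^{-1}(Z\setminus Z_0)$. Theorem 3.1, applied to a compact neighbourhood $K\subset V$ of $E$, gives total boundedness. In particular, a sequence in $X\setminus Z$ converging to a point of $Z_0$ has a Cauchy subsequence, so $\omega$ is not complete. ∎

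## 5. Pseudoconcave boundary points and Theorem C

**Proposition 5.1.** *Let $\Omega$ be a domain in a complex manifold of dimension $n\ge2$, and let $o\notin\Omega$. Let $\rho$ be a smooth strictly psh function near $o$ with $\rho(o)=0$ and $d\rho(o)\ne0$. Suppose that $\{\rho\ge0\}\setminus\{o\}\subset\Omega$ near $o$. Then no complete Kähler metric on $\Omega$ has $\mathrm{Ric}\le0$ near $o$.*

In particular, taking $\rho=\operatorname{Re}z_1+|z|^2$, local nonexistence holds at isolated punctures in every dimension, with no lower Ricci bound.

*Proof.* Let $\omega$ be a Kähler metric on $\Omega$ with $\mathrm{Ric}\le0$ near $o$, and let $d$ be its distance function. Take coordinates centred at $o$, and write $B_R=\{|z|<R\}$. Choose $R$ so small that the hypotheses hold on a neighbourhood of $\overline B_{2R}$, that $d\rho\neq0$ there, and that for some $c>0$
$$\rho(z)\ge\rho(x)+\operatorname{Re}P_x(z)+c|z-x|^2\qquad(x,z\in\overline B_{2R}).\tag{7}$$
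Here $P_x$ is the holomorphic Levi polynomial of $\rho$ at $x$, with $P_x(x)=0$. Put
$$W=B_R\cap\{\rho>0\},\qquad\Sigma=\partial B_R\cap\{\rho\ge0\}.$$
The set $\Sigma$ is a nonempty compact subset of $\Omega$. We shall show that $d(\cdot,\Sigma)$ is bounded on $W$. Since $o\in\overline W$ and $o\notin\Omega$, the Hopf–Rinow theorem then shows that $\omega$ is not complete.

**Step 1: the volume form.** Let $x\in W$. By (7), the set $\{P_x=0\}\cap\{|z-x|\le R\}$ lies in $\{\rho>0\}\subset\Omega$. Its intersection with $\{|z-x|=R\}$ lies in the fixed compact set $\overline B_{2R}\cap\{\rho\ge cR^2\}\subset\Omega$.

The hypersurface $\{P_x=0\}$ has positive dimension, and $\log\det g$ is psh. The maximum principle therefore gives $\det g\le C$ on $W$. Since $d\rho\ne0$, it follows that
$$\mathrm{Vol}\big(W\cap\{\rho\le t\}\big)\le Ct\qquad(t>0).\tag{8}$$

**Step 2: a Faber–Krahn inequality.** We compare real and complex Hessians, following an idea of Cheng and Yau. Let $D\Subset W$ be a smoothly bounded domain. Let $v\le0$ be its first Dirichlet eigenfunction, with $\Delta v=-\lambda_1v$ and $\min v=-1$.

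Where the real Hessian $D^2v$ is nonnegative, so is its conjugate by the complex structure. The average of these two matrices is the real form of $2(v_{j\bar k})$. Concavity of $\det^{1/2n}$ and the arithmetic–geometric mean inequality give, at such points,
$$\det D^2v\le4^n(\det v_{j\bar k})^2\le4^n(\lambda_1/n)^{2n}(\det g)^2.$$
By Alexandrov's maximum principle [GT, Lemma 9.2] and the bound $\det g\le C$,
$$1\le C\int_{\{D^2v\ge0\}}\det D^2v\;d\mathrm{Leb}\le C'\lambda_1^{2n}\,\mathrm{Vol}(D),$$
with constants independent of $D$. Hence every Lipschitz function $\zeta\ge0$ with compact support in $W$ satisfies
$$\int\zeta^2\le C\,\mathrm{Vol}(\{\zeta>0\})^{1/2n}\int|\partial\zeta|^2.\tag{9}$$
To see this, apply the eigenvalue bound to $(\zeta-\varepsilon)_+$ on the components of a smoothly bounded open set between $\{\zeta\ge\varepsilon\}$ and $\{\zeta>0\}$, and let $\varepsilon\to0$.

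**Step 3: growth of $\rho$.** *Let $x\in W$, $\delta=\rho(x)$ and $0<s<d(x,\Sigma)$. If $\rho\le2\delta$ on $W\cap B_\omega(x,s)$, then $s\le C_1\delta^{1/4n}$, where $C_1$ is independent of $x$ and $s$.*

Define $s_j$ and $\eta_j$ as in Step 4 of the proof of Theorem 3.1. Put
$$k_j=\frac\delta2-2^{-j-2}\delta,\qquad w_j=(\rho-k_j)_+,\qquad a_j=\mathrm{Vol}\big(W\cap B_\omega(x,s_j)\cap\{\rho>k_j\}\big).$$
The function $\eta_jw_j$ on $W$ has compact support, because $k_j>0$ and $s<d(x,\Sigma)$. Since $\Delta\rho\ge0$,
$$\int_W|\partial(\eta_jw_j)|^2=\int_Ww_j^2|\partial\eta_j|^2-\int_W\eta_j^2w_j\,\Delta\rho\le C\,4^j\delta^2s^{-2}a_j.$$
On the set defining $a_{j+1}$ we have $\eta_jw_j\ge2^{-j-3}\delta$. So (9) gives
$$a_{j+1}\le C\,16^js^{-2}a_j^{1+1/2n}.$$
The sets defining the $a_j$ all contain a fixed neighbourhood of $x$. Lemma 2.1 therefore gives $a_0\ge c\,s^{4n}$, while (8) gives $a_0\le C\delta$. This proves Step 3.

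**Step 4: chaining.** Put $s(x)=2C_1\rho(x)^{1/4n}$, and start from any $x_0\in W$. As long as $d(x_j,\Sigma)>s(x_j)$, Step 3 provides a point $x_{j+1}\in W$ with
$$d(x_j,x_{j+1})<s(x_j),\qquad\rho(x_{j+1})>2\rho(x_j).$$
Since $\rho$ is bounded, the process stops at some $x_J$ with $d(x_J,\Sigma)\le s(x_J)$. Therefore
$$d(x_0,\Sigma)\le\sum_{j=0}^Js(x_j)\le2C_1\big(\sup_W\rho\big)^{1/4n}\sum_{j\ge0}2^{-j/4n}.$$
This bound is independent of $x_0$. ∎

### Proof of Theorem C

Suppose that $\Omega\cap B$ is not pseudoconvex for some coordinate ball $B$. By the characterization of pseudoconvexity through Hartogs figures [FG, Chapter II], there are $r\in(0,1)$ and an injective holomorphic map $\Phi:\mathbb D^2\to\mathbb C^2$ that sends
$$\{z\in\mathbb D^2:\ |z_1|>1-r\ \text{ or }\ |z_2|<r\},$$
but not all of $\mathbb D^2$, into $\Omega\cap B$. By the maximum principle, $\Phi(\mathbb D^2)\subset B$. Thus $A=\mathbb D^2\setminus\Phi^{-1}(\Omega)$ is a nonempty relatively closed subset of $\mathbb D^2$ contained in $\{|z_1|\le1-r,\ |z_2|\ge r\}$.

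Fix $z^0\in A$ and $\varepsilon>0$ with $2\varepsilon<\min(1,-\log|z_2^0|)$. On $\mathbb D^2\cap\{z_2\ne0\}$ the function
$$\rho_0=-\log|z_2|+\varepsilon|z|^2$$
is strictly psh and has no critical point. Its upper limit as $|z_2|\to1$ is at most $2\varepsilon<\rho_0(z^0)$. So $\rho_0|_A$ attains its maximum at some point $o\in A$. In the chart given by $\Phi$, the function
$$\rho=\rho_0-\rho_0(o)-\tfrac\varepsilon2|z-o|^2$$
is negative on $A\setminus\{o\}$ and satisfies the hypotheses of Proposition 5.1. This is a contradiction, so $\Omega$ is locally Stein.

A locally Stein domain in a Stein manifold is Stein [DG]. Conversely, a Stein manifold embeds properly in some $\mathbb C^m$. The induced metric is complete, and it has $\mathrm{Ric}\le0$ by the Gauss equation. ∎

## 6. Proof of Theorem D

It suffices to treat $n=k+1$. The general case follows by taking products with suitably scaled Poincaré discs. We use coordinates $(z,w)\in\mathbb C^k\times\mathbb C$ and put $t=\log|z|^2$.

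### Part (1)

On $(\mathbb B^k\setminus\{0\})\times\mathbb D$ put
$$\tau=-t>0,\qquad\varphi_0=-\tau-\log\tau,\qquad\psi=-\log(1-|w|^2).$$
By (5), $\omega_0=dd^c\varphi_0$ is a Kähler metric on $\mathbb B^k\setminus\{0\}$, with
$$\det g_0=|z|^{-2k}(1+\tau^{-1})^{k-1}\tau^{-2},\qquad|\partial\varphi_0|^2_{\omega_0}=(1+\tau)^2.$$
It is complete, because $\omega_0\ge i\partial\log\tau\wedge\bar\partial\log\tau$ and $\log\tau$ is proper. The Poincaré metric $\omega_1=dd^c\psi$ satisfies $\psi_{w\bar w}=e^{2\psi}$ and $|\partial\psi|^2_{\omega_1}=|w|^2$.

Let $S=e^{k\varphi_0+\psi}=|z|^{2k}\tau^{-k}e^\psi$, and define
$$\omega=dd^c(\varphi_0+S)=(1+kS)\,\omega_0+S\,\omega_1+S\,i\partial\log S\wedge\bar\partial\log S.$$
Then $\omega\ge\omega_0+e^{k\varphi_0}\omega_1$. Along a path of finite length, $z$ therefore stays in a compact subset of $\mathbb B^k\setminus\{0\}$, and then $w$ stays in a compact subset of $\mathbb D$. So $\omega$ is complete.

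The formula for the determinant of a rank one perturbation gives
$$\det g=(1+kS)^k\det g_0\cdot Se^{2\psi}\Big(1+\frac{k^2S(1+\tau)^2}{1+kS}+|w|^2\Big)=\tau^{-k-2}e^{3\psi}P,$$
where
$$P=(1+kS)^{k-1}(1+\tau^{-1})^{k-1}\Big[(1+kS)(1+|w|^2)+k^2|z|^{2k}\tau^{-(k-2)}(1+\tau^{-1})^2e^\psi\Big].$$
The functions $|z|^2$, $|w|^2$, $\tau^{-1}$ and $e^\psi$ have psh logarithms, and this property is preserved by sums and products. Since $k\ge2$, $P$ is a polynomial in these four functions with nonnegative coefficients. So $\log P$ is psh, and
$$-\mathrm{Ric}(\omega)\ge(k+2)\,dd^c(-\log\tau)+3\,\omega_1>0.$$
The last inequality holds because $-\log\tau$ is strictly psh in $z$, by (5). ∎

### Part (2)

The example is a cusp over Calabi's Ricci-flat metric on $\mathcal O_{\mathbb P^{k-1}}(-k)$ [Ca]. We verify its properties directly. Put
$$\chi(x)=\frac1k\int_0^x\frac{(1+\xi)^{1/k}-1}{\xi}\,d\xi,\qquad\Psi=\log|z|^2+\chi\big(|z|^{2k}|w|^2\big).$$
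The function $\chi$ is smooth on $[0,\infty)$. Let $s=kt+\log|w|^2$, $q(s)=\chi(e^s)$ and $y=(1+e^s)^{1/k}$. Then
$$q'=\frac{y-1}k>0,\qquad q''=k^{-2}e^sy^{1-k}>0.$$
So $\Psi$ is psh on $\mathbb C^{k+1}$. The set $M=\{\Psi<0\}$ is a star-shaped pseudoconvex domain, and it contains the line $L=\{z=0\}$.

On $M\setminus L$ put $F=-\log(-\Psi)$ and $\omega=dd^cF$. This form is smooth and semipositive. Where $w\ne0$ we have $dd^cs=k\,dd^ct$, so
$$\omega=e^F\big(y\,dd^ct+q''\,i\partial s\wedge\bar\partial s\big)+i\partial F\wedge\bar\partial F.\tag{10}$$
The form $dd^ct$ has rank $k-1$. We also have
$$\partial s\wedge\partial F=e^F\frac{dw}w\wedge\partial t,\qquad(dd^c|z|^2)^k=ke^{kt}(dd^ct)^{k-1}\wedge i\partial t\wedge\bar\partial t.$$
Taking the top exterior power of (10) therefore gives
$$\det g=e^{(k+2)F}y^{k-1}q''e^{-s}=k^{-2}e^{(k+2)F}.$$
By continuity, $\det g=k^{-2}e^{(k+2)F}$ also where $w=0$. Thus $\omega$ is a Kähler metric on $M\setminus L$ with $\mathrm{Ric}(\omega)=-(k+2)\omega$.

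To prove completeness, consider a path of finite length. By (10), $F$ is bounded along it, so $\Psi$ stays in a compact subset of $(-\infty,0)$. For $s\ge0$ we have $q''\ge1/(2k^2)$, so (10) also shows that $s$ is bounded above along the path. Hence $t=\Psi-\chi(e^s)$ is bounded, and so is $|w|^2=e^{s-kt}$. The path therefore stays in a compact subset of $M\setminus L$, and $\omega$ is complete. ∎

In this example $g_{w\bar w}(z,0)=|z|^{2k}/(k^2|t|)\to0$ as $z\to0$. This is the failure of the Euclidean lower bound mentioned in the introduction.
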